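\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage{cite}

\newcommand{\rr}[1]{\mathbf R^{#1}}
\newcommand{\nm}[2]{\Vert #1\Vert _{#2}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\newcommand{\eabs}[1]{\langle #1\rangle}
\newcommand{\sets}[2]{\{ \, #1\, ;\, #2\, \} }
\newcommand{\op}{\operatorname{Op}}
\newcommand{\SG}{\operatorname{SG}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ep}{\varepsilon}
\newcommand{\fy}{\varphi}
\newcommand{\cS}{\mathscr S}
\newcommand{\cB}{\mathcal B}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\title[Global wave-front sets and the Kakeya conjecture]{Propagation of global wave-front sets of modulation space types, and the Kakeya conjecture}
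\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Wave-front, modulation space, bicharacteristic, Schr\"odinger equation, Kakeya set, decoupling}

\subjclass[2020]{35A18, 35A21, 42B35, 42B37}

\begin{document}

\begin{abstract}
We study whether wave-front sets at spatial infinity, with respect to the modulation spaces $M^{p,q}$, consist of bicharacteristics. Let $1\le p<2$. For Helmholtz, Klein-Gordon and Schr\"odinger operators with lower order $\SG$ perturbations, we prove that the order of decay of a solution in $M^{p,q}$ is constant along bicharacteristics in dimensions two and three. We also prove that the validity of this statement in all dimensions is equivalent to the Kakeya conjecture. The main step is the estimate
$\nm f{L^p}\le C_\ep \nm {\eabs D^\ep e^{it\Delta}f}{L^p(\rr n\times [1,2])}$,
which we show to be equivalent to the Minkowski form of the Kakeya conjecture in $\rr {n+1}$.
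\end{abstract}

\maketitle

\section{Introduction}\label{sec0}

A natural problem for a linear operator $T$ is to decide which properties of a temperate solution to $Tf=g$ are carried from one part of phase space to another. Suppose for instance that $T=1+\Delta$ and $g\in \cS (\rr d)$. Then $f$ is smooth, but it need not decay. The part of $f$ with frequencies near a unit vector $\xi _0$ travels along lines parallel to $\xi _0$, and one expects it to have the same order of decay in all the directions $x_0+\tau \xi _0$. This is true when decay is measured in weighted $L^2$ spaces, by Melrose's version at infinity of H\"ormander's propagation theorem (cf. \cite{Me}, and see also \cite{CoMa}).

In \cite{CJT}, Coriasco, Johansson and Toft introduced global wave-front sets with respect to general spaces $\cB$, in particular modulation spaces, and established microlocality and microellipticity. As the next problems they proposed to describe these sets as unions of bicharacteristics, and to study propagation for equations of hyperbolic and Schr\"odinger types. Such questions have since been approached through mapping properties of Fourier integral operators (cf. \cite{CJT2,CNR,Ni}). Outside the Hilbert space case these operators in general lose derivatives or decay.

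For $T=1+\Delta$ and the modulation spaces $M^{p,q}$, this approach loses $(d-1)|1/p-1/2|$ orders of decay. The Bochner-Riesz conjecture would reduce the loss to an arbitrary $\ep >0$ when
\begin{equation}\label{BRrange}
\frac {2d}{d+1}\le p\le \frac {2d}{d-1}.
\end{equation}
That conjecture is a theorem for $d=2$ (cf. \cite{CaSj,Ho}), and for $d=3$ it follows from the local smoothing estimate in the recent preprint \cite{OAI}, which we do not use. Outside \eqref{BRrange} the norms of the relevant Fourier multipliers grow like a power, and for $p=1$ they give no improvement at all.

\medspace

In this paper we show that there is nevertheless a propagation theorem for all $1\le p\le 2$, and that the only possible obstruction to it is geometric. Let $s_p(f;x,\xi )$ be the order of decay of $f$ in $M^{p,q}$, in the direction $x$ and at the frequency $\xi$ (Definition \ref{defindex}). We consider operators $\op (a)$ with
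\begin{equation}\label{symbol}
a(x,\xi )=a_0(\xi )+a_1(x,\xi ),\qquad a_0\in \SG ^{0,\mu}\ \text{real-valued},\quad a_1\in \SG ^{-1,\mu},
\end{equation}
at points where the hypersurface $a_0=0$ has definite second fundamental form. Then we have the following:
\begin{itemize}
\item If $1\le p\le 2$ and the Kakeya conjecture holds in $\rr d$, then $s_p(f)$ is constant along bicharacteristics, outside the wave-front set of $\op (a)f$ (Theorem \ref{thmprop}). By the theorems of C\'ordoba \cite{Cor} and of Wang and Zahl \cite{WZ}, this is unconditional for $d=2$ and $d=3$.

\item Conversely, if this propagation property holds for $1+\Delta$ in every dimension, for a single $p<2$, then the Kakeya conjecture holds in every dimension (Theorem \ref{thmequiv2}).

\item It is necessary to use the order of decay, since the wave-front set with respect to one fixed modulation space with $p<2$ need not be a union of bicharacteristics. For $p>2d/(d-1)$ the order of decay does not propagate either. In the plane it propagates if and only if $p\le 4$ (Section \ref{sec5}).
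\end{itemize}
Here and below, the Kakeya conjecture means its Minkowski form, which is recalled in Definition \ref{defkakeya}.

These results rest on an estimate for evolution equations. For the Schr\"odinger equation on $\rr n$ it reads
\begin{equation}\label{reverse}
\nm f{L^p(\rr n)}\le C_\ep \nm {\eabs D^\ep e^{it\Delta}f}{L^p(\rr n\times I)},\qquad f\in \cS (\rr n),\ \ep >0,
\end{equation}
where $I$ is an interval. Thus $L^p$ regularity on some time interval is inherited at every time, although $e^{it\Delta}$ loses $2n|1/p-1/2|$ derivatives at each fixed $t\neq 0$ (cf. \cite{Mi}). For $(2n+2)/(n+2)\le p\le 2$, the estimate follows by duality from the local smoothing conjecture for the Schr\"odinger equation (cf. \cite{Ro}). For smaller $p$ the dual bound is false. In Theorem \ref{thmequiv1} we prove that, for each $n$ and each $1\le p<2$,
$$
\eqref{reverse}\ \text{holds}\quad \Longleftrightarrow \quad \text{the Kakeya conjecture holds in}\ \rr {n+1}.
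$$

Since the work of Fefferman \cite{Fe}, many estimates for oscillatory integrals have been known to imply the Kakeya conjecture. In the opposite direction, bounds for tubes have given partial results on such estimates, beginning with Bourgain \cite{Bo}. We are not aware of an earlier equivalence of the kind above.

\medspace

Roughly speaking, the $L^p$ norm with $p<2$ of a wave is small when its mass is concentrated. This may happen because the tubes of its wave packets overlap, or because the packets interfere. The Kakeya conjecture excludes the first alternative. It also shows that many tubes spend a substantial time at, or below, the height which dominates the $L^p$ norm. For these tubes, the refined decoupling theorem in \cite{GIOW} excludes the second alternative.

Refined decoupling was combined with incidence bounds, for the restriction problem, by Wang and Wu \cite{WW}. We also use Tao's projective transformation in \cite{Ta}. The converse results use Fefferman's idea of sending waves along the tubes of a Kakeya set, and a product argument as in Keleti \cite{Ke}. We do not treat the $\psi e$-component of the wave-front set, principal symbols which depend on $x$, or non-convex characteristic sets.

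\medspace

The contents are arranged in the following way. Section \ref{sec1} collects the facts on wave-front sets, Kakeya sets and wave packets which we need. The estimate for evolution equations is proved in Section \ref{sec2}, and the propagation theorem in Section \ref{sec3}. Section \ref{sec4} contains the converse results, and Section \ref{sec5} gives examples. Two elementary lemmas on Kakeya sets are proved in Appendix A.

\section{Preliminaries}\label{sec1}

In this section we fix the notation and state the results which we take from the literature. Throughout, $d=n+1\ge 2$, and we write $x=(x',t)$ and $\xi =(\xi ',\xi _d)$ for points in $\rr d$. Intervals are compact, with non-empty interiors. A quantity is called \emph{negligible} if it is $O(R^{-N})$ for every $N$, as $R\to \infty$.

We let $L^p_s$ consist of all $f$ such that $\eabs x^sf\in L^p$, and we let $M^{p,q}_s$ be the modulation space with the weight $\eabs x^s$ (cf. \cite{Gr}). The class $\SG ^{m,\mu}$ consists of all smooth $a$ such that
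$$
|D_x^\alpha D_\xi ^\beta a(x,\xi )|\le C_{\alpha ,\beta}\eabs x^{m-|\alpha |}\eabs \xi ^{\mu -|\beta |},
$$
and $\op (a)=a(x,D)$.

Let $f\in \cS '(\rr d)$ and $z_0=(x_0,\xi _0)\in (\rr d\setminus 0)\times \rr d$. Following \cite{CJT}, we say that $z_0\notin \WF ^e_{\cB}(f)$ if $\psi \cdot \fy (D)f\in \cB$ for some cutoff functions $\psi$ and $\fy$. Here $\fy \in C_0^\infty$ equals $1$ near $\xi _0$. The function $\psi$ is smooth, and for large $|x|$ it is homogeneous of degree zero and equals $1$ in a conical neighbourhood of $x_0$.

\begin{defn}\label{defindex}
Let $p,q\in [1,\infty ]$. The \emph{order of decay} of $f$ at $z_0$ is
$$
s_p(f;z_0)=\sup \sets {s}{z_0\notin \WF ^e_{M^{p,q}_s}(f)}.
$$
\end{defn}

By the next lemma, $s_p$ does not depend on $q$. The set where $s_p(f)\le s$ is the $(e,\cap )$-type wave-front set in \cite{CJT}, with respect to the sequence $(M^{p,q}_{s+1/j})_{j\ge 1}$.

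Let $W\subseteq (\rr d\setminus 0)\times \rr d$ be open. A \emph{test family} in $W$ is a bounded family $b=(b_R)_{R\ge 1}$ in $C_0^\infty (W)$, and we set $\op _R(b)=b_R(x/R,D)$. After a dilation, these are semiclassical pseudo-differential operators with $h=1/R$, and we use their calculus freely (cf. \cite[Chapter 4]{Zw}). Their kernels are bounded by $C_N\eabs {x-y}^{-N}$, so they are uniformly bounded on every $L^p$.

The remainder after $N$ terms in a composition formula is $R^{-N}\op _R(r)$, with $r_R$ bounded in $\cS (\rr {2d})$. For such $r$ and $f\in \cS '$ we have $\nm {\op _R(r)f}{L^p}=O(R^{N_f})$, where $N_f$ depends only on $f$.

\begin{lemma}\label{lemindex}
Let $p,q\in [1,\infty ]$, $s\in \mathbf R$ and $f\in \cS '(\rr d)$. Then:
\begin{enumerate}
\item $\WF ^e_{M^{p,q}_s}(f)=\WF ^e_{L^p_s}(f)$;

\item if $s<s_p(f;z_0)$, then
\begin{equation}\label{dyadic}
\nm {\op _R(b)f}{L^p}=O(R^{-s})
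\end{equation}
for every test family in some neighbourhood of $z_0$. For test families in the complement of $\WF ^e_{\cS}(f)$, the left-hand side is negligible;

\item if \eqref{dyadic} holds for a test family such that $|b_R|\ge c>0$ near $z_0$ for large $R$, then $s\le s_p(f;z_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cutoff functions act continuously on $L^p_s$ and on $M^{p,q}_s$, and the two norms are equivalent for functions with Fourier transforms supported in a fixed compact set. Hence $\psi _1\fy _1(D)$ maps each of these spaces into the other. If $\psi _1$ and $\fy _1$ have small enough supports, then $\psi _1\fy _1(D)(f-\psi \fy (D)f)\in \cS$. This gives (1).

Let $b$ be supported close to $z_0$, and let $\zeta \in C_0^\infty (\rr d\setminus 0)$ equal $1$ near the projection of its support. Then $\op _R(b)f$ and $\op _R(b)\zeta (x/R)\psi \fy (D)f$ have a negligible difference. Together with a partition of unity, this gives (2).

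In (3), a microlocal parametrix gives $\nm {\zeta (x/R)\fy (D)f}{L^p}=O(R^{-s})$, for some $\zeta$ and $\fy$ which equal $1$ near $x_0$ and $\xi _0$. We sum over $R=\lambda ^j$, with $\lambda >1$ close to $1$. It follows that $\psi \fy (D)f\in L^p_{s'}$ for some $\psi$ and every $s'<s$.
\end{proof}

\medspace

We turn to Kakeya sets. Let $E_\delta$ be the $\delta$-neighbourhood of the set $E$.

\begin{defn}\label{defkakeya}
Let $\kappa _d$ be the infimum of all $\kappa$ for which there is a constant $c>0$ such that $|E_\delta |\ge c\delta ^\kappa$, whenever $0<\delta <1$ and $E\subseteq \rr d$ contains a unit segment in every direction. The \emph{Kakeya conjecture in $\rr d$} is the assertion $\kappa _d=0$.
\end{defn}

We have $\kappa _2=0$ by \cite{Cor}, and $\kappa _3=0$ by \cite[Theorem 1.2]{WZ}. Cartesian powers of $E$ show that
\begin{equation}\label{product}
\kappa _{kd}\ge k\kappa _d,\qquad k=1,2,\dots .
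\end{equation}

The following two lemmas are proved in Appendix A. They concern lines
\begin{equation}\label{lines}
\ell _i(t)=(y_i+tv_i,t),\qquad y_i,v_i\in \rr n,\quad i=1,\dots ,N.
\end{equation}
For an interval $J$, we let $Z_\delta (J)$ be the set of all $(x',t)$ such that $t\in J$ and $|x'-y_i-tv_i|\le \delta$ for some $i$.

\begin{lemma}\label{lemcover}
Assume that $\kappa _d=0$. Let $I$ be an interval, let $C_0,\beta >0$, and let $\delta >0$ be small enough, depending on these data. Let $E$ be a union of $k$ cubes of side $\delta$, and assume that the lines \eqref{lines} satisfy $|y_i|,|v_i|\le C_0$ and
$$
|\sets {t\in I}{\ell _i(t)\notin E}|\le \delta ^\beta .
$$
If the points $\ell _i(t_0)$ are $\delta$-separated for some $|t_0|\le C_0$, then $N\le \delta ^{1-\beta}k$.
\end{lemma}

\begin{lemma}\label{lemcompress}
Let $0<\kappa <\kappa _d$ and $c_0>0$. Then there are constants $c,C>0$ and, for arbitrarily small $\delta$, lines \eqref{lines} such that $|y_i|,|v_i|\le c_0$, the points $y_i$ are $3\delta$-separated, and
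$$
N\ge c\delta ^{-n},\qquad |Z_\delta ([1,2])|\le C\delta ^\kappa .
$$
\end{lemma}

\medspace

Finally we recall some facts on wave packets. Let $\phi \in C_0^\infty (\rr n)$ be real-valued, and set $U(t)=e^{it\phi (D)}$. Choose $w$ such that $\widehat w\in C_0^\infty ((-1,1)^n)$ and $\sum _{k\in \mathbf Z^n}|\widehat w(\eta -k)|^2=(2\pi )^{-n}$, where the Fourier transform is unitary. For
$$
\nu =(y,\eta )\in R^{1/2}\mathbf Z^n\times R^{-1/2}\mathbf Z^n
$$
we set
\begin{gather*}
w_\nu (x')=R^{-n/4}e^{i\scal {x'}\eta}w(R^{-1/2}(x'-y)),\qquad u_\nu (x',t)=U(t)w_\nu (x'),
\\
y_\nu (t)=y-t\nabla \phi (\eta ),\qquad \ell _\nu (t)=(y_\nu (t),t).
\end{gather*}
The functions $w_\nu$ form a Parseval frame for $L^2(\rr n)$. By Taylor's formula for $\phi$ at $\eta$, we have
\begin{equation}\label{molecule}
u_\nu (x',t)=R^{-n/4}e^{i\scal {x'}\eta}w_{\nu ,t}(R^{-1/2}(x'-y_\nu (t))),
\end{equation}
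where the functions $w_{\nu ,t}$ are bounded in $\cS (\rr n)$ when $|t|\le CR$.

Let $F_\nu$ be any functions of the form on the right-hand side of \eqref{molecule}, with $t$ fixed and with profiles which are bounded in $\cS$. Then Schur's test gives
\begin{equation}\label{bessel}
\Big \Vert \sum c_\nu F_\nu \Big \Vert _{L^2(\rr n)}^2\le C\sum |c_\nu |^2 .
\end{equation}

We need the refined decoupling theorem of Guth, Iosevich, Ou and Wang \cite[Theorem 4.2]{GIOW}, which was found independently by Du and Zhang and is based on \cite{BD}. We state it for the packets $u_\nu$. For these, the integral of $|u_\nu |^r$ over $\rr n\times RI$ is comparable to $R\cdot (R^{-n/2})^{r/2-1}$.

\begin{prop}\label{propdec}
Let $\phi ''$ be definite on the closed ball $\Omega$, let $2\le r\le 2(d+1)/(d-1)$, let $\vartheta ,C_0>0$, and let $I$ be an interval. Let $\mathcal W$ be a set of $\nu =(y,\eta )$ with $|y|\le C_0R$ and $\eta \in \Omega$, and let $1/2\le |c_\nu |\le 1$. Assume that each point in $Y\subseteq \rr n\times RI$ is within distance $R^{1/2+\vartheta}$ of $\ell _\nu$ for at most $m$ indices $\nu \in \mathcal W$, where $m\ge 1$. Then
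$$
\int _Y\Big |\sum _{\nu \in \mathcal W}c_\nu u_\nu \Big |^r\, dx\le CR^{1+\vartheta}(mR^{-n/2})^{r/2-1}\, \# \mathcal W .
$$
\end{prop}

\section{Lower bounds for evolution equations of Schr\"odinger type}\label{sec2}

In this section we prove that the $L^p$ norm of $U(t)f$ at any time is controlled by its mean value over a time interval.

\begin{thm}\label{thmcore}
Assume that $\kappa _d=0$. Let $1\le p\le 2$, $\ep >0$, let $I$ and $J$ be intervals, and let $\phi ''$ be definite on the closed ball $\Omega$. Then there is a constant $C$ such that
\begin{equation}\label{core}
\nm {U(t_0)f}{L^p}^p\le CR^{\ep -1}\int _{RI}\nm {U(t)f}{L^p}^p\, dt,
\end{equation}
when $R\ge 1$, $t_0\in RJ$, $f\in L^p(\rr n)$ and $\supp \widehat f\subseteq \Omega$.
\end{thm}

The main part of the proof is the following localized version.

\begin{lemma}\label{lemcore}
Assume that $\kappa _d=0$. Let $1\le p<2$, $\ep ,C_0>0$, let $I$ be an interval, and let $\chi \in C_0^\infty (\rr n)$ be supported in a closed ball on which $\phi ''$ is definite. Let $f=\chi (D)f_0$, where $f_0$ is supported in $|x'|\le C_0R$ and $\nm {f_0}{L^p}\le 1$. Then, for large $R$,
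$$
\nm f{L^p}^p\le CR^{\ep -1}\int _{RI}\nm {U(t)f}{L^p}^p\, dt+CR^{-1}.
$$
\end{lemma}

\begin{proof}
Let $0<\vartheta <1/4$ be small, and set
$$
\sigma =p/2,\quad \rho =R^{1/2+\vartheta},\quad \delta =\rho /R,\quad \beta =\vartheta /2,\quad K=\delta ^{-2\beta /\sigma}.
$$
Since $1/2\le \sigma <1$ and $\delta \ge R^{-1/2}$, we have
\begin{equation}\label{parameters}
1\le K\le R^\vartheta \quad \text{and}\quad \delta ^\beta \ge R^{-\vartheta /4}.
\end{equation}
Let $u(\cdot ,t)=U(t)f$ and $c_\nu =(f,w_\nu )_{L^2}$. Then $u=\sum c_\nu u_\nu$ and $\sum |c_\nu |^2=\nm f{L^2}^2\le C$. The sum of $|c_\nu |$ over $|y|>2C_0R$ is negligible. From now on we let $\nu$ run over the $O(R^n)$ indices with $|y|\le 2C_0R$ and $c_\nu \neq 0$.

\medspace

\emph{Step 1. The dominating height.}
Divide $\rr d$ into half-open lattice cubes $Q$ of side $\rho$, and let $kQ$ be the concentric cube of side $k\rho$. We write $\nu \sim Q$ if $\ell _\nu$ meets $5Q$, and set
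$$
g(Q)=\rho ^{-n}\sum _{\nu \sim Q}|c_\nu |^2 .
$$
Fix an interval $I_1$ in the interior of $I$ such that $0\notin I_1$. Let $\mathcal Q_0$ consist of the cubes which meet $t=0$, and let $\mathcal Q_1$ consist of those which meet $\rr n\times RI_1$. At most $C\delta ^{-d}$ of these cubes have $g(Q)\neq 0$.

For $Q\in \mathcal Q_0\cup \mathcal Q_1$, the packets with $\nu \not \sim Q$ are negligible on $4Q$. Hence \eqref{bessel} shows that, for every $t$,
\begin{equation}\label{localL2}
\int _{(x',t)\in 4Q}|u(x',t)|^2\, dx'\le C\rho ^ng(Q)
\end{equation}
up to a negligible term.

We give the weight $\delta ^{-1}$ to each cube in $\mathcal Q_0$, and the weight $1$ to each cube in $\mathcal Q_1$. Let $N(\lambda )$ be the total weight of the cubes with $g(Q)\ge \lambda$, and choose $\alpha >0$ such that
$$
\Lambda \equiv \sup _{\lambda >0}\lambda ^\sigma N(\lambda )=\alpha ^\sigma N(\alpha ).
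$$
The $k$-th largest value of $g^\sigma$ on $\mathcal Q_0$ is at most $\delta \Lambda /k$. Outside the cubes with $g\neq 0$, the function $f$ is negligible in $L^p$. Therefore H\"older's inequality and \eqref{localL2} give
\begin{equation}\label{upper}
\nm f{L^p}^p\le C\rho ^n\sum _{Q\in \mathcal Q_0}g(Q)^\sigma +CR^{-1}\le CR^{-1}(\rho ^d\Lambda \log R+1).
\end{equation}
If $\Lambda \le R^{-d}$, then the lemma follows. We assume that $\Lambda >R^{-d}$, so that $\alpha$ is bounded from below by a fixed power of $R$.

\medspace

\emph{Step 2. Selection of wave packets.}
Let $\mathcal Y$ be the set of $Q\in \mathcal Q_1$ with $0<g(Q)<K\alpha$, and let $Y_k$ be the union of $kQ$ for $Q\in \mathcal Y$. Then $Y_4\subseteq \rr n\times RI$ for large $R$. We say that $\nu$ is \emph{light} if
$$
|\sets {t\in RI_1}{\ell _\nu (t)\in Y_1}|>\delta ^\beta R,
$$
and \emph{heavy} otherwise. Set
$$
v=\sum _{\nu \ \mathrm{light}}c_\nu u_\nu \quad \text{and}\quad M=R\sum _{\nu \ \mathrm{light}}|c_\nu |^2 .
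$$

If $\nu$ is heavy, then $\ell _\nu (t)$ lies in a cube with $g\ge K\alpha$ for all $t\in RI_1$ outside a set of measure at most $\delta ^\beta R$. We apply Lemma \ref{lemcover}, after dilation by $1/R$. It follows that each horizontal layer in $\mathcal Q_0\cup \mathcal Q_1$ contains at most $C\delta ^{1-\beta}N(K\alpha )$ cubes such that $\nu \sim Q$ for some heavy $\nu$. For large $R$, the total weight of these cubes is at most
$$
C\delta ^{-\beta}N(K\alpha )\le C\delta ^{-\beta}K^{-\sigma}N(\alpha )=C\delta ^\beta N(\alpha )\le N(\alpha )/2 .
$$

Consequently, there are cubes of total weight at least $N(\alpha )/2$ for which $g(Q)\ge \alpha$, and for which only light indices contribute to $g(Q)$. For each $\nu$, the cubes with $\nu \sim Q$ have total weight at most $C/\delta$. By summing $g$ with its weights over the former cubes, we get
\begin{equation}\label{mass}
\rho ^d\alpha N(\alpha )\le CM .
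\end{equation}
In particular, $M$ is bounded from below by a fixed power of $R$, and negligible terms can be absorbed in the estimates which follow.

Since $\sigma <1$, we also have
$$
\sum _{Q\in \mathcal Y}g(Q)\le \int _0^{K\alpha}N(\lambda )\, d\lambda \le C(K\alpha )^{1-\sigma}\Lambda \le CK\alpha N(\alpha ).
$$
Hence \eqref{localL2} and \eqref{mass} give
\begin{equation}\label{L2bound}
\nm u{L^2(Y_4)}^2\le CKM .
\end{equation}

\medspace

\emph{Step 3. Correlation between $u$ and $v$.}
By adding one bump function for each $Q\in \mathcal Y$, we obtain a function $\zeta \ge 0$ which is supported in $Y_2$, is at least $1$ on $Y_1$, and whose derivatives of order $k$ are $O(\rho ^{-k})$. Set
$$
v_1(x',t)=\sum _{\nu \ \mathrm{light}}c_\nu \zeta (\ell _\nu (t))u_\nu (x',t).
$$
Since $U(t)$ is unitary, $(u(\cdot ,t),u_\nu (\cdot ,t))_{L^2}=c_\nu$ for every $t$. Therefore
$$
\int u\overline {v_1}\, dx=\sum _{\nu \ \mathrm{light}}|c_\nu |^2\int \zeta (\ell _\nu (t))\, dt\ge \delta ^\beta M .
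$$

The function $v_1$ vanishes for $t\notin RI$, and it is negligible in $L^2$ outside $Y_4$. Furthermore, the functions $R^\vartheta (\zeta -\zeta (\ell _\nu (t)))u_\nu$ have the form \eqref{molecule}, with profiles bounded in $\cS$. Hence \eqref{bessel} gives
$$
\nm {\zeta v-v_1}{L^2(\rr d)}\le CR^{-\vartheta}M^{1/2}.
$$
In combination with \eqref{L2bound} we obtain
$$
\delta ^\beta M\le C\int _{Y_2}|uv|\, dx+CK^{1/2}R^{-\vartheta}M .
$$
By \eqref{parameters}, the last term can be absorbed for large $R$. Thus
\begin{equation}\label{correlation}
M\le CR^\vartheta \int _{Y_2}|uv|\, dx .
\end{equation}

\medspace

\emph{Step 4. Decoupling.}
Fix $r$ such that $2<r\le 2(d+1)/(d-1)$ and $1/p+1/r\ge 1$. We write $A\lessapprox B$ if $A\le CR^{C_1\vartheta}B$, where $C_1$ depends only on $p$ and $d$. We claim that
\begin{equation}\label{Lrbound}
\int _{Y_2}|v|^r\, dx\lessapprox \alpha ^{r/2-1}M .
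\end{equation}

In fact, apart from terms which can be absorbed, the light indices split into $O(\log R)$ classes $\mathcal W$, in each of which $\lambda /2<|c_\nu |\le \lambda$ for some $\lambda$. If $Q\in \mathcal Y$ and $\ell _\nu$ passes within distance $\rho$ of a point in $2Q$, then $\nu \sim Q$. Since $g(Q)<K\alpha$, this happens for at most
$$
m=4K\alpha \rho ^n\lambda ^{-2}
$$
indices in $\mathcal W$. If $\mathcal W$ is non-empty, then $m\ge 1$, because every light line meets $Y_1$. By Proposition \ref{propdec}, the integral corresponding to $\mathcal W$ is at most
$$
CR^{1+\vartheta}\lambda ^r(K\alpha R^{n\vartheta}\lambda ^{-2})^{r/2-1}\, \# \mathcal W\lessapprox \alpha ^{r/2-1}R\lambda ^2\, \# \mathcal W\le 4\alpha ^{r/2-1}M,
$$
and \eqref{Lrbound} follows.

Define $\theta \in (0,1]$ by $\theta (1/p-1/2)=1/2-1/r$, so that $\theta /p+(1-\theta )/2+1/r=1$. By H\"older's inequality and \eqref{L2bound}--\eqref{Lrbound} we get
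$$
M\lessapprox \nm u{L^p(Y_2)}^\theta \nm u{L^2(Y_2)}^{1-\theta}\nm v{L^r(Y_2)}
\lessapprox \nm u{L^p(Y_2)}^\theta \, \alpha ^{\theta (1/p-1/2)}M^{1-\theta /p}.
$$
Hence $\alpha ^{\sigma -1}M\lessapprox \nm u{L^p(Y_2)}^p$. By \eqref{mass} we have $\rho ^d\Lambda \le C\alpha ^{\sigma -1}M$. The lemma now follows from \eqref{upper}, by choosing $\vartheta$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcore}]
The case $p=2$ is trivial, so let $p<2$. There is a finite set of intervals such that each $I-\tau$, $\tau \in J$, contains one of them. Hence we may assume that $t_0=0$. Let $\chi$ be as in Lemma \ref{lemcore} and equal to $1$ on $\Omega$. Since $U(t)\chi (D)$ is bounded on $L^p$, locally uniformly in $t$, we may assume that $R$ is large.

Let $\zeta _k(x')=\zeta (x'/R-k)$, $k\in \mathbf Z^n$, be a partition of unity with $\zeta \in C_0^\infty$, and set $f_k=\chi (D)(\zeta _kf)$. Then $f=\sum f_k$, and the rapid decay of the kernel of $\chi (D)$ gives
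$$
\nm f{L^p}^p\le C\sum _k\nm {f_k}{L^p}^p+CR^{-1}\nm f{L^p}^p .
$$
By Fourier's inversion formula for $\zeta$, we have $U(t)(\zeta _kf)=b_t(x'/R-k,D)U(t)f$, where
$$
b_t(y,\eta )=(2\pi )^{-n/2}\chi (\eta )\int e^{i\scal y\omega}e^{it(\phi (\eta +\omega /R)-\phi (\eta ))}\widehat \zeta (\omega )\, d\omega .
$$
These symbols are bounded in $\cS (\rr {2n})$ for $t\in RI$. Therefore
$$
\sum _k\nm {U(t)f_k}{L^p}^p\le C\nm {U(t)f}{L^p}^p,\qquad t\in RI .
$$
We apply Lemma \ref{lemcore} to translates of the functions $f_k$, and sum over $k$. This gives \eqref{core} with the additional term $CR^{-1}\nm f{L^p}^p$ on the right-hand side, which is absorbed for large $R$.
\end{proof}

\begin{cor}\label{corschr}
If $\kappa _{n+1}=0$, then \eqref{reverse} holds for every $1\le p\le 2$ and every interval $I$. In particular, it holds for $n=1$ and $n=2$.
\end{cor}

\begin{proof}
Let $f=\sum _{j\ge 0}f_j$ be a Littlewood-Paley decomposition. We apply Theorem \ref{thmcore} to $f_j(2^{-j}\, \cdot \, )$, with $R=4^j$ and $\phi (\eta )=-|\eta |^2$ on a large ball. This gives
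$$
\nm {f_j}{L^p}\le C2^{j\ep /2}\nm {e^{it\Delta}f_j}{L^p(\rr n\times I)}\le C2^{-j\ep /2}\nm {\eabs D^\ep e^{it\Delta}f}{L^p(\rr n\times I)},
$$
and it remains to sum over $j$.
\end{proof}

\section{Wave-front sets and bicharacteristics}\label{sec3}

In this section we deduce the propagation theorem for operators with symbols of the form \eqref{symbol}. Note that $a_1$ is allowed to be complex-valued.

\begin{defn}\label{defbichar}
We say that $\xi _0$ is a \emph{convex point} for $a_0$ if $a_0(\xi _0)=0$, $\nabla a_0(\xi _0)\neq 0$, and $a_0''(\xi _0)$ is definite on the orthogonal complement of $\nabla a_0(\xi _0)$. A \emph{bicharacteristic segment} over $\xi _0$ is a set
$$
\gamma =\sets {(x_0+\tau \nabla a_0(\xi _0),\xi _0)}{0\le \tau \le \tau _0}
$$
which is contained in $(\rr d\setminus 0)\times \rr d$.
\end{defn}

\begin{thm}\label{thmprop}
Assume that $d=2$ or $d=3$, or more generally that $\kappa _d=0$. Let $1\le p\le 2$, let $a$ be as in \eqref{symbol}, and let $f\in \cS '(\rr d)$. Let $\gamma$ be a bicharacteristic segment over a convex point for $a_0$, such that
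$$
\gamma \cap \WF ^e_{\cS}(\op (a)f)=\emptyset .
$$
Then $s_p(f)$ is constant on $\gamma$.
\end{thm}

After a rotation we may assume that, near $\xi _0$,
\begin{equation}\label{factor}
a_0(\xi )=e(\xi )(\xi _d-\phi (\xi ')),\qquad e\neq 0,\quad \nabla \phi (\xi _0')=0,
\end{equation}
where $\phi \in C_0^\infty (\rr n)$ and $\phi ''(\xi _0')$ is definite. The bicharacteristic segments over $\xi _0$ then have the form
$$
\gamma _J=\sets {((x_0',t),\xi _0)}{t\in J}.
$$
We set $L=D_t-\phi (D')$, and remove $a_1$ by the usual conjugation.

\begin{lemma}\label{lemconj}
Let $W$ be a small neighbourhood of $\gamma _J$, and let $f\in \cS '(\rr d)$, $p\in [1,\infty ]$ and $N\ge 1$. Then there is a test family $b$ in $W$ such that $|b_R|\ge c>0$ near $\gamma _J$ for large $R$, and
$$
\nm {L\op _R(b)f-\op _R(b/e)\op (a)f}{L^p(\rr n\times RJ)}=O(R^{-N}).
$$
\end{lemma}

\begin{proof}
The functions $r_R(y,\xi )=Ra_1(Ry,\xi )/e(\xi )$ are bounded in $C^\infty (W)$. By the composition formula, $L\op _R(b)-\op _R(b/e)\op (a)$ has the symbol expansion
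$$
R^{-1}(-iHb-r_Rb)+\sum _{k\ge 2}R^{-k}P_kb,\qquad H=\partial _{y_d}-\scal {\nabla \phi (\xi ')}{\partial _{y'}}.
$$
Here $P_k$ are differential operators whose coefficients are bounded in $C^\infty (W)$.

Fix $t_1\in J$. For $y_d$ in a small neighbourhood of $J$ we solve the transport equations
$$
iHb_j+r_Rb_j=\sum _{k=2}^{j+1}P_kb_{j+1-k},\qquad j=0,1,\dots .
$$
On $y_d=t_1$ we prescribe that $b_j=0$ for $j\ge 1$, and that $b_0$ is a cutoff function with small support which equals $1$ near $(x_0',\xi _0)$. Then the $b_j$ are supported close to the line through $\gamma _J$, their derivatives are bounded uniformly in $R$, and $|b_0|\ge c$ near $\gamma _J$.

We let $b$ be the sum of sufficiently many terms $R^{-j}b_j$, multiplied by a cutoff function in $y_d$ which equals $1$ near $J$. The derivatives of this cutoff function do not contribute on $\rr n\times RJ$, and the assertion follows.
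\end{proof}

\begin{proof}[Proof of Theorem \ref{thmprop}]
Let $\Omega$ be a small closed ball with centre $\xi _0'$, and let $\chi \in C_0^\infty (\Omega )$ equal $1$ near $\xi _0'$. Integration of \eqref{core} with respect to $t_0$ gives
\begin{equation}\label{spacetime}
\nm u{L^p(\rr n\times RJ)}\le CR^\ep \nm u{L^p(\rr n\times RI)},\qquad u(\cdot ,t)=U(t)\chi (D)u_0,
\end{equation}
for $u_0\in L^p$ and any intervals $I$ and $J$. This is the only place where the assumptions on $p$ and $\kappa _d$ are used.

Let $z_j=((x_0',t_j),\xi _0)$, $j=1,2$, be points on $\gamma$, and let $s<s_p(f;z_1)$. Choose an interval $J$, with $t_1$ and $t_2$ in its interior, such that $\gamma _J$ is a bicharacteristic segment which avoids $\WF ^e_{\cS}(\op (a)f)$. Let $I\subseteq J$ be a small interval around $t_1$. Let $b$ be given by Lemma \ref{lemconj}, with $W$ small and $N$ large, and set $F=\op _R(b)f$. By Lemmas \ref{lemindex} (2) and \ref{lemconj} we have
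$$
\nm F{L^p(\rr n\times RI)}=O(R^{-s})\quad \text{and}\quad \nm {LF}{L^p(\rr n\times RJ)}=O(R^{-N}).
$$
Furthermore, $F-\chi (D')F$ is negligible in $L^p$.

Set $u(\cdot ,t)=U(t-Rt_1)\chi (D)F(\cdot ,Rt_1)$. The norm of $U(t)\chi (D)$ on $L^p$ grows at most polynomially in $t$. Hence Duhamel's formula gives $\nm {F-u}{L^p(\rr n\times RJ)}=O(R^{-s})$, if $N$ is large enough. By \eqref{spacetime} we obtain
$$
\nm F{L^p(\rr n\times RJ)}=O(R^{\ep -s}).
$$
We multiply $b$ by a cutoff function in $y_d$, supported in $J$ and equal to $1$ near $t_2$. Lemma \ref{lemindex} (3) then gives $s_p(f;z_2)\ge s-\ep$. Consequently $s_p(f;z_2)\ge s_p(f;z_1)$, and the result follows by symmetry.
\end{proof}

\section{Equivalence with the Kakeya conjecture}\label{sec4}

In this section we show that the hypothesis $\kappa _d=0$ cannot be avoided.

\begin{thm}\label{thmequiv1}
Let $n\ge 1$. Then the following conditions are equivalent:
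\begin{enumerate}
\item the Kakeya conjecture holds in $\rr {n+1}$;

\item \eqref{reverse} holds for every $\ep >0$, every $p\in [1,2]$ and every interval $I$;

\item for some $p\in [1,2)$, \eqref{reverse} holds with $I=[1,2]$ for every $\ep >0$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thmequiv2}
The following conditions are equivalent:
\begin{enumerate}
\item the Kakeya conjecture holds in every dimension;

\item the conclusion of Theorem \ref{thmprop} holds in every dimension;

\item for some $p\in [1,2)$, and every $d$ and every $f\in L^\infty (\rr d)$ such that $(1+\Delta )f=0$, the function $s_p(f)$ is constant on bicharacteristic segments.
\end{enumerate}
\end{thm}

The proofs use two lemmas. We assume that \eqref{factor} holds. We fix $\chi \in C_0^\infty (\rr n)$ which equals $1$ near $\xi _0'$, and which is supported in a small ball where $\phi ''$ is definite and $|\nabla \phi |\le 1/100$. We also fix $0<c_0<1/200$ such that every $|v|\le c_0$ equals $-\nabla \phi (\eta )$, for some $\eta$ in a fixed compact subset of the interior of $\{ \chi =1\}$.

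\begin{lemma}\label{lemwaves}
Let $1\le p\le 2$, let $\delta$ be small and set $R=\delta ^{-n-3}$. Assume that the lines \eqref{lines} satisfy $|y_i|,|v_i|\le c_0$, and that the points $y_i$ are $3\delta$-separated. Then there is a function $f_0$, supported in $|x'|\le R/100$ and with $|f_0|\le 1$, such that $u(\cdot ,t)=U(t)\chi (D)f_0$ has the following properties:
\begin{enumerate}
\item if $J\subseteq [-2,2]$ is an interval, then
$$
\nm u{L^p(\rr n\times RJ)}^p\le CR^d|Z_\delta (J)|^{1-p/2}(N\delta ^n)^{p/2};
$$

\item if $|\tau |\le 2$ and the points $y_i+\tau v_i$ are $2\delta$-separated, then
$$
\nm {u(\cdot ,R\tau )}{L^p}^p\ge cR^nN\delta ^n .
$$
In particular, this holds when $|\tau |\le \delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $v_i=-\nabla \phi (\eta _i)$. Let $\psi \neq 0$ be smooth and supported in the open unit ball, with $0\le \psi \le 1$. Set
$$
\widetilde u(x',t)=\sum _ie^{i(\scal {x'}{\eta _i}+t\phi (\eta _i))}\psi \Big (\frac {x'-Ry_i-tv_i}{R\delta}\Big ),\qquad f_0=\widetilde u(\cdot ,0).
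$$
By Taylor's formula for $\phi$, the function $u$ is given by the same sum for $|t|\le 2R$, after each $\psi$ has been changed by a term which is $O(R^{-1}\delta ^{-2})$ in $\cS$. Since $N\le C\delta ^{-n}$, we get
$$
\nm {(u-\widetilde u)(\cdot ,t)}{L^r}\le C\delta (R\delta )^{n/r},\qquad r=p,2.
$$
This is $O(\delta )$ times the norm of a single term in $\widetilde u$, so it suffices to prove (1) and (2) for $\widetilde u$.

The terms in $f_0$ have disjoint supports. Hence the $L^2$ norms of $u(\cdot ,t)$ and $\widetilde u(\cdot ,t)$ are at most $CN^{1/2}(R\delta )^{n/2}$. For $t\in RJ$, the function $\widetilde u$ is supported in $RZ_\delta (J)$, and H\"older's inequality gives (1). In (2), the terms in $\widetilde u(\cdot ,R\tau )$ have disjoint supports.
\end{proof}

\begin{lemma}\label{lemglue}
Let $p,q\in [1,\infty ]$ and $R_j\to \infty$. Let $u_j(\cdot ,t)=U(t)\chi (D)f_j$, where $f_j$ is supported in $|x'|\le R_j/100$ and $|f_j|\le 1$. Assume that
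$$
\nm {u_j}{L^p(\rr n\times R_j[5/4,7/4])}\le A_j\quad \text{and}\quad \nm {u_j}{L^p(\rr n\times R_j[-1/4,1/4])}\ge B_j,
$$
where $A_j\ge R_j^{-C}$ and $B_j/A_j\to \infty$. Then there are a bounded solution to $a_0(D)f=0$, a number $s$ and a bicharacteristic segment $\gamma$ over a convex point, such that exactly one endpoint of $\gamma$ belongs to $\WF ^e_{M^{p,q}_s}(f)$.

If in addition $B_j\ge R_j^\vartheta A_j$ for some $\vartheta >0$, then $f$ and $\gamma$ can be chosen such that $s_p(f)$ is not constant on $\gamma$.
\end{lemma}

\begin{proof}
By passing to a subsequence we may assume that $R_{j+1}\ge 2R_j$ and $B_j\ge 4^jR_j^\sigma A_j$. Here $\sigma =0$ in the first case, and $\sigma =\vartheta /2$ in the second case. We translate $u_j$ by $R_je_1$, where $e_1$ is a unit vector in $\rr n$. Since $|\nabla \phi |\le 1/100$ on $\supp \chi$, integration by parts in the kernel of $U(t)\chi (D)$ gives
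\begin{equation}\label{tails}
|u_j(x)|\le C_N(R_j+|x|)^{-N}
\end{equation}
when $|x'-R_je_1|\ge R_j/20$ and $|t|\le 2|x'|+R_j$.

For large $s$, the series
$$
f=\sum _j2^{-j}A_j^{-1}R_j^{-s}u_j
$$
converges uniformly. Its Fourier transform is supported in the graph of $\phi$ over $\supp \chi$, so $a_0(D)f=0$. Consider the cones
$$
\Gamma _0=\sets x{|t|\le |x'|/2},\qquad \Gamma _1=\sets x{7|x'|/5\le t\le 8|x'|/5}.
$$

If $x\in \Gamma _1$ and $|x'-R_je_1|\le R_j/20$, then $t\in R_j[5/4,7/4]$. Hence $f\in L^p_s(\Gamma _1)$, by \eqref{tails}. It follows that $\WF ^e_{L^p_s}(f)$ has no points over the interior of $\Gamma _1$.

The set where $|x'-R_je_1|\le R_j/20$ and $|t|\le R_j/4$ is contained in $\Gamma _0$. By \eqref{tails}, the $L^p$ norm of $f$ over this set is at least $2^{j-1}R_j^{\sigma -s}$ for large $j$. Thus $f\notin L^p_{s-\sigma}(\Gamma _0)$. By compactness and a partition of unity, some $(x,\xi )\in (\Gamma _0\setminus 0)\times \supp \widehat f$ belongs to $\WF ^e_{L^p_{s-\sigma}}(f)$.

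The line through $x$ with direction $(-\nabla \phi (\xi '),1)$ reaches the interior of $\Gamma _1$ without passing through the origin. In view of Lemma \ref{lemindex} (1), this proves both assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmequiv1}]
By Corollary \ref{corschr}, it suffices to prove that (3) implies (1). Let $\phi (\eta )=-|\eta |^2$ near $\xi _0'=0$. After dilation by $R^{1/2}$, (3) gives
$$
\nm {u(\cdot ,0)}{L^p}^p\le C_\ep R^{\ep -1}\nm u{L^p(\rr n\times [R,2R])}^p
$$
for the functions $u$ in Lemma \ref{lemwaves}. If $0<\kappa <\kappa _d$, then we may use the lines in Lemma \ref{lemcompress}. This gives $1\le C_\ep R^\ep \delta ^{\kappa (1-p/2)}$ for arbitrarily small $\delta$, where $R=\delta ^{-n-3}$. For small $\ep$ this is a contradiction. Hence $\kappa _d=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmequiv2}]
By Theorem \ref{thmprop}, it suffices to prove that (3) implies (1). Assume that (1) fails, and let $p\in [1,2)$. By \eqref{product}, there are $d$ and $\kappa <\kappa _d$ such that $\kappa (1-p/2)>1$. Let $a_0(\xi )=1-|\xi |^2$, and apply Lemma \ref{lemwaves} to the lines in Lemma \ref{lemcompress}, for a sequence $\delta _j\to 0$. The hypotheses in Lemma \ref{lemglue} then hold with
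$$
A_j^p=CR_j^d\delta _j^{\kappa (1-p/2)}\quad \text{and}\quad B_j^p=cR_j^d\delta _j .
$$
The quotient $B_j/A_j$ grows like a positive power of $R_j$. Hence (3) fails.
\end{proof}

\section{Examples}\label{sec5}

We first list some operators which are covered by Theorem \ref{thmprop}. Thereafter we examine to what extent its conclusion can be improved.

\begin{example}
All zeros of the symbols
$$
|\xi |^2-1,\qquad \xi _d^2-|\xi '|^2-1\qquad \text{and}\qquad \xi _d+|\xi '|^2
$$
are convex points. Hence Theorem \ref{thmprop} applies to the Helmholtz operator on $\rr 2$ and $\rr 3$, and to the Klein-Gordon and Schr\"odinger operators in one and two space dimensions. We may add any differential operator whose coefficients satisfy $|D^\alpha c(x)|\le C_\alpha \eabs x^{-1-|\alpha |}$.

For instance, let $(-\Delta _g+V-1)f\in \cS (\rr 3)$, where $V$ and $g_{jk}-\delta _{jk}$ satisfy these estimates. Then, for $1\le p\le 2$ and all $q$ and $s$, the set
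$$
\bigcap _{j\ge 1}\WF ^e_{M^{p,q}_{s+1/j}}(f)
$$
contains every bicharacteristic segment which it meets.
\end{example}

\begin{example}
The Fourier transform gives a statement on the local wave-front sets $\WF ^\psi$ in \cite{CJT}. Let $f\in \mathscr E'(\rr 3)$ be a single layer on the sphere, that is, $(|x|^2-1)f=0$. Then $(1+\Delta )\widehat f=0$, and
$$
(x,\xi )\in \WF ^\psi _{\mathscr FL^p_s}(f)\quad \Longleftrightarrow \quad (\xi ,-x)\in \WF ^e_{L^p_s}(\widehat f).
$$
Let $1\le p\le 2$, $|x|=1$, and assume that $\xi$ is not normal to the sphere at $x$. It follows that the order of $\mathscr FL^p$ regularity of $f$ at $(x,\xi )$ depends only on $x$ and the tangential part of $\xi$.
\end{example}

In the next example we show that the order of decay cannot be replaced by membership in one space.

\begin{example}
Let $1\le p<2$ and let $a_0$ have a convex point. By Besicovitch's construction (cf. \cite[Chapter X, Section 1]{St}), for every $\ep >0$ there are $2^k$ rectangles in the plane with sides $1$ and $2^{-k}$, whose union has measure less than $\ep$, and which become disjoint when each is translated two units along its long side.

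We group the rectangles by direction and position, with a small fixed precision. The unions of the groups have bounded overlap. Hence some group, with $N$ rectangles say, has a union of measure at most $C\ep N2^{-k}$. We apply a rigid motion and a dilation by $3/4$, so that its translated rectangles are almost vertical and centred near the origin, while the original ones are centred near $t=3/2$.

We regard their axes as lines \eqref{lines} in a vertical plane in $\rr d$, and set $\delta =2^{-k}/5$. Then the points $y_i+\tau v_i$ are $3\delta$-separated for $|\tau |\le 1/4$, and
$$
|Z_\delta ([5/4,7/4])|\le C\ep N\delta ^n .
$$
For a sequence $\ep _j\to 0$, Lemma \ref{lemwaves} gives the hypotheses in Lemma \ref{lemglue} with $B_j/A_j\ge c\ep _j^{1/2-1/p}$. Consequently $\WF ^e_{M^{p,q}_s}(f)$ fails to be a union of bicharacteristics, for some $s$ and some solution to $a_0(D)f=0$.
\end{example}

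\begin{example}
Let $p>2d/(d-1)$. In Lemma \ref{lemglue} we let every $f_j$ equal one fixed function in $C_0^\infty$ such that $\chi (D)f_j\neq 0$. By stationary phase, $\nm {u_j(\cdot ,t)}{L^p}\le C|t|^{-n(1/2-1/p)}$. Hence we may take
$$
A_j=CR_j^{d/p-n/2}\quad \text{and}\quad B_j=c .
$$
The exponent is negative, so the conclusion of Theorem \ref{thmprop} fails for such $p$.

Now let $d=2$ and $2\le p\le 4$. Let $u$ be as in \eqref{spacetime}, let $\zeta \in C_0^\infty (\mathbf R)$ equal $1$ on $J-I$, and let $\chi _1$ be a cutoff function, with slightly larger support than $\chi$, which equals $1$ on $\supp \chi$. For $t\in RJ$ we have
$$
u(\cdot ,t)=\frac 1{R|I|}\int _{RI}\zeta \Big (\frac {t-\tau}R\Big )U(t-\tau )\chi _1(D)u(\cdot ,\tau )\, d\tau .
$$
Up to a constant, the right-hand side is the Fourier multiplier $\chi _1(\xi _1)\widehat \zeta (R(\xi _2-\phi (\xi _1)))$, applied to the restriction of $u$ to $\mathbf R\times RI$. By the Carleson-Sj\"olin theorem for curves with non-zero curvature (cf. \cite{CaSj,Ho}), its norm on $L^p(\rr 2)$ is $O(R^\ep )$. Thus \eqref{spacetime} holds, and the proof of Theorem \ref{thmprop} applies.

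Summing up, in the plane the conclusion of Theorem \ref{thmprop} holds for $p\in [1,\infty ]$ if and only if $p\le 4$.
\end{example}

\section*{Appendix A}

Here we prove Lemmas \ref{lemcover} and \ref{lemcompress}. We use repeatedly that $|E_{C\delta}|$ and $|E_\delta |$ are comparable, for any set $E$ and fixed $C$. We also use the involution
$$
\Pi (x',t)=(x'/t,1/t),
$$
which maps the line $(y+tv,t)$ to the line $(v+ty,t)$, and which is bi-Lipschitz on compact subsets of $t\neq 0$.

\begin{proof}[Proof of Lemma \ref{lemcover}]
First let $F$ be a union of $N$ unit segments with $\delta$-separated directions. We claim that
\begin{equation}\tag{A.1}
|F_\delta |\ge c_\ep \delta ^{n+\ep}N,\qquad \ep >0 .
\end{equation}
In fact, the $\delta$-caps around these directions cover a proportion at least $cN\delta ^n$ of the sphere. A given point is missed by $m$ independent random rotations of the caps with probability at most $e^{-cmN\delta ^n}$. Hence some $m\le C\log (2/\delta )/(N\delta ^n)$ rotations cover a $\delta$-net of the sphere. The union of the corresponding rotations of $F_{3\delta}$ contains a unit segment in every direction. Since $\kappa _d=0$, we get $m|F_{4\delta}|\ge c_\ep \delta ^{\ep /2}$, which gives (A.1).

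By a translation we may assume that $t_0=0$. Let $I_1\subseteq I$ be an interval of length $|I|/4$ and with distance at least $|I|/4$ to $0$, and set $G=\bigcup \ell _i(I_1)$. The segments $\Pi (\ell _i(I_1))$ have lengths bounded from below, and their directions $(y_i,1)$ are $c\delta$-separated. Hence (A.1) gives
$$
|G_\delta |\ge c\delta ^{n+\beta /2}N .
$$

On the other hand, divide $I_1$ into intervals $I'$ of equal length, comparable to $\delta$. For each $i$, at most $C\delta ^{\beta -1}$ of the pieces $\ell _i(I')$ are disjoint from $E$. The other pieces are contained in $E_{C\delta}$. Therefore
$$
|G_\delta |\le C\delta ^dk+C\delta ^{n+\beta}N .
$$
For small $\delta$ the last term can be absorbed, and $N\le C\delta ^{1-\beta /2}k\le \delta ^{1-\beta}k$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemcompress}]
For arbitrarily small $\delta$ there is a set $E$ which contains a segment of length $4$ in every direction, and satisfies $|E_\delta |\le C\delta ^\kappa$. Let $y_i$ run through the points of $\delta \mathbf Z^n$ in the unit ball. The segment in $E$ with direction $(y_i,1)$ has height at least $2$. Hence some translate of it by a vector in $\mathbf Z^d$ contains
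$$
S_i=\sets {(v_i+ty_i,t)}{1/2\le t\le 1},
$$
for some $v_i\in [0,1]^n$. The $\delta$-neighbourhood of $\bigcup S_i$ is contained both in a fixed ball and in $E_\delta +\mathbf Z^d$, so its measure is at most $C\delta ^\kappa$.

By applying $\Pi$, it follows that the lines $(y_i+tv_i,t)$ satisfy $|Z_\delta ([1,2])|\le C\delta ^\kappa$. Finally we multiply all $y_i$ and $v_i$ by a small constant, and keep a fixed proportion of the lines for which the points $y_i$ are $3\delta$-separated.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo} J. Bourgain, \emph{Besicovitch type maximal operators and applications to Fourier analysis}, Geom. Funct. Anal. \textbf{1} (1991), 147--187.

\bibitem{BD} J. Bourgain, C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. \textbf{182} (2015), 351--389.

\bibitem{CaSj} L. Carleson, P. Sj\"olin, \emph{Oscillatory integrals and a multiplier problem for the disc}, Studia Math. \textbf{44} (1972), 287--299.

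\bibitem{CNR} E. Cordero, F. Nicola, L. Rodino, \emph{Boundedness of Fourier integral operators on $\mathscr FL^p$ spaces}, Trans. Amer. Math. Soc. \textbf{361} (2009), 6049--6071.

\bibitem{Cor} A. C\'ordoba, \emph{The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. \textbf{99} (1977), 1--22.

\bibitem{CJT} S. Coriasco, K. Johansson, J. Toft, \emph{Global wave-front sets of Banach, Fr\'echet and modulation space types, and pseudo-differential operators}, J. Differential Equations \textbf{254} (2013), 3228--3258; arXiv:0912.3366.

\bibitem{CJT2} S. Coriasco, K. Johansson, J. Toft, \emph{Calculus, continuity and global wave-front properties for Fourier integral operators on $\mathbf R^d$}, arXiv:1307.6249.

\bibitem{CoMa} S. Coriasco, L. Maniccia, \emph{Wave front set at infinity and hyperbolic linear operators with multiple characteristics}, Ann. Global Anal. Geom. \textbf{24} (2003), 375--400.

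\bibitem{Fe} C. Fefferman, \emph{The multiplier problem for the ball}, Ann. of Math. \textbf{94} (1971), 330--336.

\bibitem{Gr} K. Gr\"ochenig, \emph{Foundations of Time-Frequency Analysis}, Birkh\"auser, Boston, 2001.

\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou, H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. \textbf{219} (2020), 779--830.

\bibitem{Ho} L. H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. \textbf{11} (1973), 1--11.

\bibitem{Ke} T. Keleti, \emph{Are lines much bigger than line segments?}, Proc. Amer. Math. Soc. \textbf{144} (2016), 1535--1541.

\bibitem{Me} R. B. Melrose, \emph{Spectral and scattering theory for the Laplacian on asymptotically Euclidian spaces}, in: Spectral and Scattering Theory (Sanda, 1992), Dekker, New York, 1994, 85--130.

\bibitem{Mi} A. Miyachi, \emph{On some singular Fourier multipliers}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{28} (1981), 267--315.

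\bibitem{Ni} F. Nicola, \emph{Boundedness of Fourier integral operators on Fourier Lebesgue spaces and affine fibrations}, Studia Math. \textbf{198} (2010), 207--219.

\bibitem{OAI} OpenAI, \emph{Critical local smoothing for the three-dimensional wave equation}, preprint, 2026, github.com/openai/math.

\bibitem{Ro} K. M. Rogers, \emph{A local smoothing estimate for the Schr\"odinger equation}, Adv. Math. \textbf{219} (2008), 2105--2122.

\bibitem{St} E. M. Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, Princeton, 1993.

\bibitem{Ta} T. Tao, \emph{The Bochner-Riesz conjecture implies the restriction conjecture}, Duke Math. J. \textbf{96} (1999), 363--375.

\bibitem{WW} H. Wang, S. Wu, \emph{Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities}, arXiv:2411.08871.

\bibitem{WZ} H. Wang, J. Zahl, \emph{Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions}, arXiv:2502.17655.

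\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, Graduate Studies in Mathematics \textbf{138}, Amer. Math. Soc., Providence, 2012.

\end{thebibliography}

\end{document}
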